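\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\bfL}{\mathbf{L}}
\newcommand{\eub}{\underline{E}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\UNil}{\operatorname{UNil}}
\newcommand{\Wh}{\operatorname{Wh}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\id}{\operatorname{id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\proofl}{\noindent{\bf Proof: }}
\newcommand{\qedl}{\hspace{6mm}\rule{2mm}{2mm}\bigskip}

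\title{Manifold models for groups with finite normalizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finite extension of the fundamental group of a closed aspherical manifold of dimension $d\ge 5$, and suppose that its non-trivial finite subgroups have finite normalizers. For Farrell-Jones groups we determine when $\Gamma$ acts properly and cocompactly on a contractible manifold. Apart from a condition on maximal finite subgroups there is exactly one obstruction, which comes from Cappell's $\UNil$-groups. For hyperbolic groups it vanishes if $d\equiv 0,3 \pmod 4$, and it can be non-zero in every other dimension $d\ge 6$. In particular Nielsen realization fails for homotopy involutions whose homotopy fixed set is finite.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

In \cite[Theorem 4.1]{DL03} Davis and L\"uck applied the $p$-chain spectral sequence to the $K$- and $L$-theory of groups $\Gamma$ with the first two of the following properties:
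\begin{itemize}
\item[(M)] Each non-trivial finite subgroup lies in exactly one maximal finite subgroup;
\item[(NM)] Non-trivial maximal finite subgroups are self-normalizing;
\item[(F)] Non-trivial finite subgroups have finite normalizers;
\item[(D)] Each infinite dihedral subgroup lies in exactly one maximal infinite dihedral subgroup.
\end{itemize}
One purpose of such computations is to construct and classify manifolds. Call a contractible topological manifold without boundary, with a proper cocompact $\Gamma$-action, a \emph{manifold model} for $\Gamma$. The Manifold Model Question of \cite{DL24} asks whether every finite extension of the fundamental group of a closed aspherical manifold has one. It is a form of the Nielsen realization problem.

We settle this question for Farrell-Jones groups satisfying (F). For such a group every non-trivial finite subgroup fixes exactly one point of a manifold model, and the model is equivariantly homotopy equivalent to the classifying space $\eub\Gamma$ for proper actions \cite[Section 2]{CDK15}. So (F) is the case of isolated singularities, and (M) is necessary. Note that (F) and (M) imply (NM).

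Let $w\colon\Gamma\to\{\pm1\}$ describe the action on $H^d(\Gamma;\zz\Gamma)\cong\zz$, where $d$ is the dimension of the aspherical manifold. Let $\bfL^w$ be the spectrum over the orbit category of $\Gamma$ whose value at $\Gamma/H$ has the homotopy groups $L_*^{\langle-\infty\rangle}(\zz H,w)$. With $\mathcal{VC}$ the family of virtually cyclic subgroups, put
$$U_n(\Gamma)~=~H_n^\Gamma(E_{\mathcal{VC}}\Gamma,\eub\Gamma;\bfL^w).$$

\begin{theorem}\label{main}
Let $\Gamma$ satisfy (F). Suppose that some subgroup of finite index is a Farrell-Jones group and is the fundamental group of a closed aspherical manifold of dimension $d\ge5$. If (M) holds, there is an invariant $o(\Gamma)\in U_d(\Gamma)$, defined up to sign. The group $\Gamma$ has a manifold model if and only if (M) holds and $o(\Gamma)=0$.
\end{theorem}

\begin{corollary}\label{positive}
Let $\Gamma$ be as in Theorem \ref{main} and satisfy (M). Then it has a manifold model in each of the following cases:
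\begin{enumerate}
\item $\Gamma$ has no element of order two;
\item $d\equiv 0,3\pmod 4$ and (D) holds, as it does if $\Gamma$ is hyperbolic or CAT(0).
\end{enumerate}
\end{corollary}

The restriction on the dimension cannot be dropped.

\begin{theorem}\label{negative}
Let $d\ge6$ and $d\equiv1,2\pmod4$. There is a hyperbolic group $\Gamma$ satisfying (F) and (M) which has no manifold model, although a subgroup $\pi$ of index two is the fundamental group of a closed orientable aspherical $d$-manifold $M$. The resulting element of order two in $\Out(\pi)$ is not induced by an involution on any closed manifold homotopy equivalent to $M$.
\end{theorem}

Davis and L\"uck \cite[Introduction]{DL24} single out three classes in which they knew no counterexample: groups satisfying (F), groups with a finite model for $\eub\Gamma$, and hyperbolic groups. The groups of Theorem \ref{negative} belong to all three.

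The closest earlier result is \cite[Theorem 1.16]{DL24}. It builds on L\"uck's Poincar\'e models \cite{L22} and gives existence if $d\equiv0\pmod4$ or if there is no infinite dihedral subgroup. It needs further hypotheses: a homological condition (H), conditions on the finite subgroups and on $w$, and a finite model for $\eub\Gamma$. Hilman, Kirstein and Kremer \cite{HKK} removed (H) for extensions by a group of odd prime order. Lemma \ref{H} below shows that (H) and the conditions on the finite subgroups and on $w$ always hold, and Lemma \ref{build} makes a finite model unnecessary. Kremer \cite{Kr} treats extensions of odd prime order with fixed sets of positive dimension. Uniqueness of models is studied by Connolly, Davis and Khan \cite{CDK14,CDK15}.

Several ideas are borrowed. We follow \cite{L22,DL24} in constructing a Poincar\'e pair for the complement of the singular set and controlling its total surgery obstruction by a transfer. The relevant periodic structure groups were computed in \cite{CDK15}. Crossing with a circle to avoid finiteness obstructions is the method of \cite{PR}. Block and Weinberger \cite{BW} first used $\UNil$ and hyperbolization to obstruct Nielsen realization, for groups which do not satisfy (F).

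We do not decide whether $o(\Gamma)$ can be non-zero for $d=5$, or whether (M) follows from the other hypotheses of Theorem \ref{main}.

The sections are:\\[1mm]
\begin{tabular}{ll}
0. & Introduction\\
\ref{sec:review}. & Review of Assembly Maps and Surgery\\
\ref{sec:poincare}. & Poincar\'e Complements\\
\ref{sec:obstruction}. & The Obstruction\\
\ref{sec:examples}. & Examples\\
 & References
\end{tabular}

\section{Review of Assembly Maps and Surgery}\label{sec:review}

Until the end of Section \ref{sec:obstruction}, $\pi\subseteq\Gamma$ is a subgroup of finite index and $B\pi$ is homotopy equivalent to a closed manifold $M$ of dimension $d\ge5$. Passing to a finite covering of $M$, we take $\pi$ to be normal. By Shapiro's Lemma $H^j(\Gamma;\zz\Gamma)$ is $\zz^w$ for $j=d$ and zero otherwise.

A \emph{Farrell-Jones group} is a group satisfying the Full Farrell-Jones Conjecture. This class contains hyperbolic and CAT(0) groups, and is closed under subgroups and overgroups of finite index \cite{BL,Lbook}. We assume that $\pi$, and hence $\Gamma$, belongs to it. This is not used in Section \ref{sec:poincare}.

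\begin{definition}
A $\Gamma$-set $\Sigma=\coprod_{i=1}^k\Gamma/F_i$ with $k\ge1$ and all $F_i$ finite is \emph{admissible} if every non-trivial finite subgroup of $\Gamma$ fixes exactly one point of $\Sigma$. We write $\partial B\Gamma=\coprod_i BF_i$, and treat it as a subspace of $B\Gamma$.
\end{definition}

An admissible set exists if and only if (M) and (NM) hold. Necessity is clear. Conversely let the $F_i$ represent the conjugacy classes of maximal finite subgroups. There are finitely many, since a non-trivial one is determined by any of its subgroups of prime order, and these form finitely many conjugacy classes \cite[IX.13.2]{Br}. Trivial $F_i$ are allowed, so that $\Sigma$ is also admissible as a $\pi$-set.

From now on we fix an admissible $\Sigma$. Let $\bfL$ be the periodic quadratic $L$-spectrum of $\zz$ and $\bfL\langle1\rangle$ its $1$-connective cover. Homology with these coefficients is always twisted by the orientation character.

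\begin{lemma}\label{assembly}
\begin{enumerate}
\item The map $\bigoplus_i\Wh_q(F_i)\to\Wh_q(\Gamma)$ is bijective for $q\le1$;
\item Each $U_n(\Gamma)$ is a torsion group, and is zero if $\Gamma$ has no element of order two. If (D) holds and $w$ has the same value $\epsilon$ on all elements of order two, then
$$U_n(\Gamma)\cong\bigoplus_{(D)}\UNil_n(\zz;\zz^\epsilon,\zz^\epsilon),$$
the sum being over the conjugacy classes of maximal infinite dihedral subgroups;
\item Let $U_n'$ be the $n$-th homotopy group of the cofiber of the assembly map
$$H_*\big((B\Gamma,\partial B\Gamma)\times S^1;\bfL\big)\to L^h_*\big((B\Gamma,\partial B\Gamma)\times S^1\big).$$
Then $U_n'\cong U_n(\Gamma)\oplus U_{n-1}(\Gamma)$. The transfer of the connected double covering of $S^1$ is multiplication by $2$ on the first summand.
\end{enumerate}
\end{lemma}

\proofl
(a) is \cite[Theorem 4.1 (d)]{DL03}.

(b) By the proof of that theorem, an infinite virtually cyclic subgroup is infinite cyclic or infinite dihedral. The assembly map for the family of finite subgroups is bijective for $\zz$, by the Shaneson splitting. For the infinite dihedral group its relative term is the $2$-primary group $\UNil$ \cite{Ca}. So the first two claims follow from \cite[Corollary 3.6]{DL03}. The last is the computation of \cite{CDK15}; see also \cite{DL24}.

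(c) By admissibility, $\eub\Gamma$ is the homotopy pushout of
$$\Sigma\longleftarrow\coprod_i\Gamma\times_{F_i}EF_i\longrightarrow E\Gamma.$$
This is the geometric form of \cite[Corollary 3.13]{DL03}. Apply $H^\Gamma_*(-;\bfL^w)$ and the Farrell-Jones Conjecture. It follows that, for the decoration $\langle-\infty\rangle$, the assembly map of $(B\Gamma,\partial B\Gamma)$ has a cofiber with homotopy groups $U_*(\Gamma)$. Here the assembly map of surgery theory is identified with the one defined by orbit categories as in \cite{CDK14}.

By the Shaneson splitting, crossing with $S^1$ smashes both source and target with $S^1_+$. This gives the direct sum. Induction from a group $G$ to $G\times\zz$, followed by restriction to $G\times2\zz$, is naturally the orthogonal sum of two copies of induction. This gives the statement about the transfer.

It remains to change the decoration. In the Bass-Heller-Swan decomposition of $K_q(\zz[G\times\zz])$ the involution exchanges the two Nil-terms. By (a), the inclusions $F_i\times\zz\to\Gamma\times\zz$ therefore induce an isomorphism on the Tate cohomology of $\Wh_q$ for $q\le0$. The Rothenberg sequences show that the relative $L$-groups with decorations $h$ and $\langle-\infty\rangle$ agree.
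\qedl

The group $\UNil_n(\zz;\zz,\zz)$ is zero for $n\equiv0,1\pmod 4$ and infinite otherwise, and $\UNil_n(\zz;\zz^-,\zz^-)\cong\UNil_{n+2}(\zz;\zz,\zz)$ \cite{Ca,CD,BR}. Hence for $\epsilon=(-1)^d$
\begin{equation}\label{unil}
\UNil_d(\zz;\zz^\epsilon,\zz^\epsilon)=0\quad\Longleftrightarrow\quad d\equiv0,3\pmod4.
\end{equation}

For a pair $(Z,\partial Z)$ with an orientation character, let $\mathbb S_n(Z,\partial Z)$ be the $n$-th homotopy group of the cofiber of the assembly map $H_*(Z,\partial Z;\bfL\langle1\rangle)\to L_*^h(Z,\partial Z)$. We use Ranicki's total surgery obstruction in the following form; see \cite{R79} and \cite[\S17 and Appendix A]{R92}, and for the transfer also \cite{DL24,Kr}.

\begin{theorem}\label{tso}
A finite Poincar\'e pair $(Z,\partial Z)$ of dimension $n\ge6$ has a homotopy invariant $s(Z,\partial Z)\in\mathbb S_n(Z,\partial Z)$ with the following properties:
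\begin{enumerate}
\item It is zero if and only if the pair is homotopy equivalent to a compact topological manifold with its boundary;
\item If the pair is the target of a normal map of degree one, then $s(Z,\partial Z)$ is, up to sign, the image of the surgery obstruction of that map;
\item A finite covering induces a transfer on $\mathbb S_n$, compatible with the transfers in homology and $L$-theory, which sends $s(Z,\partial Z)$ to the invariant of the covering pair.
\end{enumerate}
\end{theorem}

We also use the standard fact that a closed manifold homotopy equivalent to $S^{n-1}\times S^1$, $n\ge5$, is homeomorphic to it.

\section{Poincar\'e Complements}\label{sec:poincare}

We show that the homotopy type of the complement of the singular set always exists and depends only on $\Gamma$. Assertion (b) of the first lemma is condition (H) of \cite{L22,DL24}. Modules, $\hom$, $\Tor$ and $\otimes$ are over $\zz\Gamma$, and $P^*=\hom(P,\zz\Gamma)$.

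\begin{lemma}\label{H}
\begin{enumerate}
\item The group $H_d(B\Gamma,\partial B\Gamma;\zz^w)$ is infinite cyclic. Evaluation on a generator $\mu$ is an isomorphism $H^d(B\Gamma,\partial B\Gamma;A)\to\zz^w\otimes A$ for every module $A$;
\item The group $H_{d-1}(BF_i;\zz^w)$ is cyclic of order $|F_i|$, and the $i$-th component $\partial_i\mu$ of $\partial\mu$ generates it;
\item If $d$ is even, $w$ is trivial on each $F_i$. If $d$ is odd, $w$ is injective on each $F_i$.
\end{enumerate}
\end{lemma}

\proofl
Let $I$ be the kernel of the augmentation $\zz\Sigma\to\zz$. The chain complex of $(E\Gamma,\coprod_i\Gamma\times_{F_i}EF_i)$ has homology $I$, concentrated in degree one. Thus
$$H_n(B\Gamma,\partial B\Gamma;\zz^w)=\Tor_{n-1}(\zz^w,I),\qquad H^n(B\Gamma,\partial B\Gamma;A)=\Ext^{n-1}(I,A).$$

A non-trivial finite subgroup fixes one point of $\Sigma$ and permutes the others freely. So $I$ is free over every finite subgroup. By Serre's construction \cite[VIII.11.1]{Br}, $\Gamma$ acts properly on a finite dimensional contractible complex. Tensoring its chain complex with $I$ over $\zz$ gives a free resolution of $I$ of finite length. Hence $I$ has the same projective dimension over $\zz\Gamma$ as over $\zz\pi$. Over $\zz\pi$ it is a first syzygy of $\zz$, so this dimension is $d-1$. It is of type $FP_\infty$ over $\zz\pi$, hence over $\zz\Gamma$. We obtain a resolution
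$$0\to P_d\to\cdots\to P_1\to I\to0$$
by finitely generated projective modules.

Since $\Ext^j(\zz\Sigma,\zz\Gamma)=0$ for $j>0$, and $H^*(\Gamma;\zz\Gamma)$ is concentrated in degree $d$, we have $I^*\cong(\zz\Sigma)^*\cong\zz\Sigma$ and an exact sequence
\begin{equation}\label{dual}
0\to I^*\to P_1^*\to\cdots\to P_d^*\xrightarrow{\mu}\zz^w\to0.
\end{equation}

(a) Under $\zz^w\otimes P_d=\hom(P_d^*,\zz^w)$ the cycles correspond to $\hom(\zz^w,\zz^w)\cong\zz$, and the surjection $\mu$ in \eqref{dual} is a generator. Evaluation on it is the map $\mu\otimes\id\colon P_d^*\otimes A\to\zz^w\otimes A$. By right exactness it is an isomorphism on the cokernel of $P_{d-1}^*\otimes A\to P_d^*\otimes A$.

(b) Let $H\ne1$ be a finite subgroup. Dimension shifting along \eqref{dual} gives
\begin{equation}\label{tate}
H_{d-1}(BH;\zz^w)=\widehat H^{-d}(H;\zz^w)\cong\widehat H^0(H;\zz\Sigma)\cong\zz/|H|.
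\end{equation}

Now read \eqref{dual} as the beginning of a projective resolution of $\zz^w$. The kernel of $P_1^*\otimes A\to P_2^*\otimes A$ is $\hom(I,A)$. The image of $I^*\otimes A$ in it consists of the maps which factor through a finitely generated free module. Denoting the quotient by $\underline{\hom}(I,A)$, we get an isomorphism, natural in $A$,
$$\Tor_{d-1}(\zz^w,A)\cong\underline{\hom}(I,A).$$
For $A=I$ the right side is a ring whose additive group is infinite cyclic by (a). Such a ring is additively generated by its unit, so $\mu$ corresponds to $\pm\id_I$. For $A=\zz[\Gamma/F_i]$ the left side is $H_{d-1}(BF_i;\zz^w)$. By naturality $\partial_i\mu$ corresponds, up to sign, to the restriction of the projection $p_i\colon\zz\Sigma\to A$.

We claim that this class generates. The module $A$ is free over $\zz\pi$, so $H^0(\pi;A)=H^1(\pi;A)=0$ and therefore $H^1(\Gamma;A)=0$. Hence every map $I\to A$ extends to $\zz\Sigma$. The group $\hom(\zz\Sigma,A)=\bigoplus_jA^{F_j}$ is spanned by the sums over the $F_j$-orbits in $\Gamma/F_i$. All these orbits are free, except possibly the one giving $p_i$. The map belonging to a free orbit factors through the norm $\zz[\Gamma/F_j]\to\zz\Gamma$. This proves the claim.

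(c) Apply \eqref{tate} to cyclic $H$. In odd degrees $H_*(BH;\zz^w)$ vanishes unless $w|_H$ is trivial. In positive even degrees it is zero if $w|_H$ is trivial and $\zz/2$ otherwise.
\qedl

Fix $\mu$. By Lemma \ref{H} and the theory of Swan complexes \cite{Sw}, \cite[Theorem 4.3]{W67}, \cite[2.21 and 2.22]{DM}, there is for each $i$ a finitely dominated $(d-1)$-dimensional Poincar\'e complex $S_i$ with these properties: it has fundamental group $F_i$ and orientation character $w|_{F_i}$, its universal covering is homotopy equivalent to $S^{d-1}$, and $[S_i]$ maps to $\partial_i\mu$. They determine $S_i$ up to homotopy equivalence over $BF_i$ preserving the fundamental class. For odd $d$ it is $S^{d-1}$ or $\rr P^{d-1}$.

\begin{definition}
A \emph{Poincar\'e complement} for $(\Gamma,\Sigma)$ is a finitely dominated connected $d$-dimensional Poincar\'e pair $(X,\partial X)$ with $\pi_1X=\Gamma$, subject to the following conditions on the preimage $\partial\wt X$ of $\partial X$ in the universal covering $\wt X$. Its $\Gamma$-set of components is $\Sigma$, each component is homotopy equivalent to $S^{d-1}$, and attaching a cone to each component makes $\wt X$ contractible.
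\end{definition}

The last condition says that $H_j(\partial\wt X)\to H_j(\wt X)$ is bijective for $j\ge1$. It implies that $(X,\partial X)\to(B\Gamma,\partial B\Gamma)$ induces isomorphisms in homology and cohomology with all local coefficients. In particular the orientation character of $X$ is $w$. We choose $[X]$ so that it maps to $\mu$.

\begin{theorem}\label{complement}
A Poincar\'e complement for $(\Gamma,\Sigma)$ exists. Any two are homotopy equivalent as pairs over $B\Gamma$, by a map preserving the fundamental classes.
\end{theorem}

\proofl
\emph{Existence.} Put $S=\coprod_iS_i$. Attach cells of dimensions $1,\ldots,d-1$ to $S$ to obtain $X_0\to B\Gamma$ such that $\pi_1X_0=\Gamma$ and $\wt X_0$ is $(d-2)$-connected. Let $\wt S$ be the preimage of $S$, let $C_*=C_*(\wt X_0,\wt S)$, and put $A=H_{d-1}(\wt S)$ and $\Omega=H_{d-1}(C_*)$. There are exact sequences
$$0\to\Omega\to C_{d-1}\to\cdots\to C_1\to I\to0,\qquad 0\to A\to H_{d-1}(\wt X_0)\to\Omega\to0.$$
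The first shows that $\Omega$ is projective. After wedging $X_0$ with infinitely many $(d-1)$-spheres we may assume that $\Omega$ is free.

Choose a section $\sigma\colon\Omega\to H_{d-1}(\wt X_0)=\pi_{d-1}(X_0)$, and attach $d$-cells along the image of a basis. The resulting space $X$ satisfies $H_j(\wt S)\cong H_j(\wt X)$ for $j\ge1$. Let $[X]\in H_d(X,S;\zz^w)$ correspond to $\mu$, and write $\partial[X]=\sum_in_i[S_i]$. Both $n_i[S_i]$ and $[S_i]$ map to the element $\partial_i\mu$ of order $|F_i|$. Hence $n_i\equiv1\pmod{|F_i|}$.

Replace $\sigma$ by $\sigma+\phi$, where $\phi\colon\Omega\to A$. The relative chain complex does not change, and $\partial[X]$ changes by the image of the value of the $d$-cocycle $\phi$ on $\mu$. By Lemma \ref{H} (a), this value is an arbitrary element of $\zz^w\otimes A=\bigoplus_i\zz$. The $i$-th generator maps to $|F_i|\cdot[S_i]$. So we can arrange $n_i=1$ for all $i$.

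The complexes $C_*(\wt S)$ and $C_*(\wt X,\wt S)\simeq P_*$ are chain equivalent to finite projective complexes. Hence so is $C_*(\wt X)$, and $X$ is finitely dominated since $\Gamma$ is finitely presented. For duality it therefore suffices to show that
$$-\cap[X]\colon H^j(X,S;\zz\Gamma)\to H_{d-j}(\wt X)$$
is bijective. By \eqref{dual} both sides vanish unless $j=1$ or $j=d$. The case $j=d$ is Lemma \ref{H} (a). For $j=1$ the maps $H^0(S;\zz\Gamma)\to H^1(X,S;\zz\Gamma)$ and $H_{d-1}(\wt S)\to H_{d-1}(\wt X)$ are isomorphisms. Up to sign they identify $-\cap[X]$ with $-\cap\partial[X]$, which is the duality isomorphism of $S$. Thus $(X,\partial X)=(X,S)$ is a Poincar\'e complement.

\emph{Uniqueness.} Let $(X',\partial X')$ be another one. The fundamental classes of its boundary components map to the $\partial_i\mu$, so we may identify $\partial X'$ with $S$ over $\partial B\Gamma$, preserving fundamental classes. Regard $X'$ as a subspace of $B\Gamma$. The pair $(B\Gamma,X')$ is $(d-1)$-connected. Hence the only obstruction to deforming $X\to B\Gamma$ into $X'$, relative to $S$, is a class
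$$\theta\in H^d(X,S;\pi_d(B\Gamma,X')).$$
Its value on $[X]$ is the image of $[X]$ in $\zz^w\otimes\pi_d(B\Gamma,X')=H_d(B\Gamma,X';\zz^w)$. The image of $[X']$ in this group is zero. By Lemma \ref{H} (a), we get $\theta=0$ once we know that $[X]$ and $[X']$ have the same image in $H_d(B\Gamma,S;\zz^w)$.

Both map to $\mu$, so their difference comes from $H_d(\partial B\Gamma,S;\zz^w)=\bigoplus_i\zz$. The boundary map from this group to $H_{d-1}(S;\zz^w)$ multiplies the $i$-th summand by $|F_i|$ and is injective. As $\partial[X]=\partial[X']$, the difference is zero.

We obtain a map $X\to X'$ over $B\Gamma$ which is the identity on $S$. It is bijective on fundamental groups and on the homology of the universal coverings, hence a homotopy equivalence.
\qedl

\section{The Obstruction}\label{sec:obstruction}

Now let the $F_i$ represent the conjugacy classes of maximal finite subgroups, and let $(X,\partial X)$ be the Poincar\'e complement. The pair $(Z,\partial Z)=(X,\partial X)\times S^1$ has the homotopy type of a finite Poincar\'e pair of dimension $d+1\ge6$. Its assembly maps agree with those of $(B\Gamma,\partial B\Gamma)\times S^1$. Comparing $\bfL\langle1\rangle$ with $\bfL$ gives an exact sequence
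$$U'_{d+2}\to H_{d+1}(Z,\partial Z;\bfL/\bfL\langle1\rangle)\to\mathbb S_{d+1}(Z,\partial Z)\to U'_{d+1}.$$
The homology of $(Z,\partial Z)$ vanishes above degree $d+1$, so the second group is $H_{d+1}(Z,\partial Z;L_0(\zz)^w)\cong\zz$. The first is a torsion group by Lemma \ref{assembly}. Thus
\begin{equation}\label{structure}
0\to H_{d+1}(Z,\partial Z;\zz^w)\to\mathbb S_{d+1}(Z,\partial Z)\to U_{d+1}(\Gamma)\oplus U_d(\Gamma)
\end{equation}
is exact.

\begin{definition}
The element $o(\Gamma)\in U_d(\Gamma)$ is the second component of the image of $s(Z,\partial Z)$ in \eqref{structure}.
\end{definition}

By Theorem \ref{complement} it depends only on $\Gamma$ and the choice of $\mu$.

\begin{lemma}\label{circle}
The pair $(X,\partial X)\times S^1$ is homotopy equivalent to a compact manifold with its boundary if and only if $o(\Gamma)=0$.
\end{lemma}

\proofl
By Theorem \ref{tso} (a) we must show that $o(\Gamma)=0$ forces $s=s(Z,\partial Z)$ to vanish. Let $(a,0)$ be the image of $s$ in \eqref{structure}. The double covering of $Z$ in the direction of $S^1$ is again $Z$, so its transfer fixes $s$. By Lemma \ref{assembly} (c) we get $2a=a$. Hence $a=0$, and $s$ is an integer multiple $m[Z]$ of the fundamental class.

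The covering of $(X,\partial X)$ belonging to $\pi$ is a Poincar\'e complement for $(\pi,\Sigma)$. So is $M$ with one open disk removed for each $\pi$-orbit in $\Sigma$. By Theorem \ref{complement} the two are homotopy equivalent. Therefore $s$ transfers to zero in the corresponding covering of $Z$. The transfer takes $[Z]$ to the fundamental class of this covering, and \eqref{structure} also holds for $(\pi,\Sigma)$. Hence $m=0$.
\qedl

It remains to remove the circle factor.

\begin{lemma}\label{necessary}
If $\Gamma$ has a manifold model, then $(X,\partial X)\times S^1$ is homotopy equivalent to a compact manifold with its boundary.
\end{lemma}

\proofl
Let $Y$ be a manifold model. It has dimension $d$. By \cite[Section 2]{CDK15} its singular set is discrete and can be identified with $\Sigma$. The manifold $N=(Y-\Sigma)/\Gamma$ has one end for each $i$.

A small submanifold neighborhood of the $i$-th end has an $F_i$-covering which is a compact manifold with an interior point removed. So the end has stable fundamental group $F_i$. The neighborhood is finite dimensional and has a finite covering of finite homotopy type, so it is finitely dominated. Thus the ends of $N$ are tame.

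Let $e(N)$ be the space of proper rays in $N$. Then $(N,e(N))$ is a finitely dominated Poincar\'e pair \cite[Chapter 10]{HR}. The universal covering of a component of $e(N)$ is the homotopy link of a point of $Y$, hence homotopy equivalent to $S^{d-1}$. As $Y$ is contractible, $(N,e(N))$ is a Poincar\'e complement.

By Siebenmann's product formula and end theorem \cite{Si,KS}, $N\times S^1$ is the interior of a compact manifold $W$. Then $(W,\partial W)\simeq(N,e(N))\times S^1$, and Theorem \ref{complement} finishes the proof.
\qedl

\begin{lemma}\label{build}
If $(X,\partial X)\times S^1$ is homotopy equivalent to a compact manifold with its boundary, then $\Gamma$ has a manifold model.
\end{lemma}

\proofl
Let $W$ be the manifold and $B=\coprod_iB_i$ its boundary, where $B_i\simeq S_i\times S^1$. Let $(\ov W,\ov B)\simeq(X,\partial X)$ be the infinite cyclic covering. A transverse preimage $V$ of a point under $W\to S^1$ lifts to $\ov W$. It cuts $\ov W$ into $W^\pm$ and $\ov B$ into $B^\pm$.

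Since $\dim B\ge5$ and all groups involved are finitely presented, we can exchange handles of index at most two \cite{Fa}, first in $B$ and then in $W$. This makes $V\cap B_i$ and $V$ connected, with fundamental groups $F_i$ and $\Gamma$. By van Kampen's Theorem $\pi_1B_i^\pm=F_i$ and $\pi_1W^\pm=\Gamma$.

All chain complexes below have coefficients in $\zz\Gamma$. We have $C_*(\ov W,V)=C_*(W^+,V)\oplus C_*(W^-,V)$, so $W^\pm$ are finitely dominated. The same argument applies to $B_i^\pm$. The finiteness obstruction $[W^-]\in\wt K_0(\zz\Gamma)$ does not depend on $V$.

\emph{Step 1: We may assume $[W^-]=0$.} Let $p$ be an idempotent matrix over $\zz F_i$, and let $z$ generate $\pi_1S^1$. Attach to $B_i$ an $h$-cobordism whose relative chain complex is given by the invertible matrix $pz+1-p$. On the negative half of the infinite cyclic covering this complex is equivalent, modulo a finite free complex, to the image of $p$ placed in one degree. So $[W^-]$ changes by $\pm[\operatorname{im}p]$, with a sign independent of $p$. By Lemma \ref{assembly} (a), every element of $\wt K_0(\zz\Gamma)$ is a sum of such classes. After attaching suitable $h$-cobordisms we choose $V$ anew.

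\emph{Step 2: An open $d$-manifold $N\simeq X$.} Let $W^-=W_0\supset W_1\supset\cdots$ be the translates of $W^-$ towards $-\infty$. The manifold $T=W^--B^-$ has dimension $d+1\ge6$, and its boundary is the interior of $V$. It has one end. A cofinal sequence of neighborhoods of this end is obtained by intersecting $T$ with the union of $W_j$ and a thinner and thinner collar of $B^-$.

These neighborhoods are homotopy equivalent to $W_j\cup B^-$. They have fundamental group $\Gamma$ and are finitely dominated. They differ from $T$ by a compact set, so their finiteness obstruction is $[W^-]=0$. By the relative end theorem \cite[Chapter X]{Si}, \cite{KS}, the end of $T$ has a collar.

Let $W'$ be the closure of such a collar in $W^-$. Then $\partial W'=B^-\cup_{\partial V}N'$ for a compact $d$-manifold $N'$, and $N'\to W'$ is a homotopy equivalence. Put
$$N=N'\cup_{\partial V}B^+\subset\ov W.$$
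We claim that this inclusion is a homotopy equivalence.

We have $N\simeq W'\cup\ov B$, and shrinking the collar does not change this homotopy type. The shrinking collars and the neighborhoods above are mutually cofinal. Hence the constant inverse system $N$ is pro-isomorphic, over $\ov W$, to the system $\{W_j\cup\ov B\}$. Its terms have fundamental group $\Gamma$, so $\pi_1N=\Gamma$.

The complex $C_*(\ov W,W^-)$ is equivalent to a finite projective complex, and the positive translates of $W^-$ exhaust $\ov W$. So there is an $l$ for which $H_*(\ov W,W_{j+l})\to H_*(\ov W,W_j)$ is zero for all $j$. The same holds for the pairs $(\ov B,\ov B\cap W_j)$. Therefore the system $\{H_*(\ov W,W_j\cup\ov B)\}$ is pro-zero. This gives $H_*(\ov W,N)=0$ and proves the claim.

\emph{Step 3: Adding the singular points.} The $F_i$-covering of $B_i$ is a closed manifold homotopy equivalent to $S^{d-1}\times S^1$, hence homeomorphic to it. So the universal covering of $\ov B_i$ is $S^{d-1}\times\rr$.

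The components of the preimage of $B^+$ in $\wt N$ are indexed by $\Sigma$, and each is a neighborhood of one end of such a cylinder. Add to each its end point. The result $Y=\wt N\cup\Sigma$ is a $d$-manifold. The action of $\Gamma$ extends to a proper action on $Y$, whose quotient is the end compactification of $N$.

The manifold $Y$ is simply connected. By Step 2, $\wt N\simeq\wt X$, and small punctured disks around the points of $\Sigma$ correspond to the components of $\partial\wt X$. The Mayer-Vietoris sequence shows that $Y$ is acyclic. Hence $Y$ is a manifold model.
\qedl

\noindent{\bf Proof of Theorem \ref{main} and Corollary \ref{positive}: }
Condition (M) is necessary by \cite[Section 2]{CDK15}. If it holds, so does (NM), and Theorem \ref{main} follows from Lemmas \ref{circle}, \ref{necessary} and \ref{build}.

By Lemma \ref{H} (c), $w$ has the value $(-1)^d$ on every element of order two. So $U_d(\Gamma)=0$ in both cases of the corollary, by Lemma \ref{assembly} (b) and \eqref{unil}. Hyperbolic and CAT(0) groups with (M) and (NM) satisfy (D) by \cite{DL24}.
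\qedl

\section{Examples}\label{sec:examples}

We begin with a realization theorem in which (M) need not be checked.

\begin{corollary}
Let $M$ be a closed aspherical manifold of dimension $d\ge5$ whose fundamental group $\pi$ is a Farrell-Jones group with trivial center. Let $G\subseteq\Out(\pi)$ be finite and nilpotent. Suppose that no automorphism of finite order representing a non-trivial element of $G$ fixes a non-trivial element of $\pi$. If $|G|$ is odd, or if $\pi$ is hyperbolic and $d\equiv0,3\pmod4$, then $G$ is induced by an action on $M$.
\end{corollary}

\proofl
Let $\Gamma$ be the preimage of $G$ in $\operatorname{Aut}(\pi)$. The hypothesis on fixed elements is (F). The finite subgroups of $\Gamma$ embed in $G$, so they are nilpotent and of bounded order.

Suppose (M) fails. Choose distinct maximal finite subgroups $F$ and $F'$ whose intersection $H\ne1$ is as large as possible. Let $F''$ be a maximal finite subgroup containing the normalizer of $H$. By nilpotence, $F''$ meets both $F$ and $F'$ in subgroups larger than $H$. Hence $F=F''=F'$, a contradiction.

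Corollary \ref{positive} now provides a manifold model $Y$. The $G$-manifold $Y/\pi$ is homeomorphic to $M$ by a map inducing the identity of $\pi$, since the Borel Conjecture holds for $M$ \cite{BL}.
\qedl

For the counterexamples we use relative strict hyperbolization \cite{ChD,DJW}. The following statement is contained in \cite[Theorem 1.1 and Section 4]{Be}.

\begin{theorem}\label{hyp}
Let $K$ be a compact connected PL manifold with non-empty boundary. There are a compact connected PL manifold $R$ and a map $R\to K$, which is a homeomorphism on the boundaries and preserves orientation characters, such that:
\begin{enumerate}
\item The fundamental groups of the boundary components inject into $\pi_1R$, and $\pi_1R$ is hyperbolic relative to those which are infinite;
\item The space $\widehat R$ obtained from $\wt R$ by attaching a cone to each boundary component has a $\pi_1R$-invariant CAT($-1$) metric.
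\end{enumerate}
\end{theorem}

\noindent{\bf Proof of Theorem \ref{negative}: }
\emph{The group.} Let $D$ be the infinite dihedral group generated by the point reflections of $\rr\times\rr^{d-1}$ in the points of $\zz\times\{0\}$. Its orientation character $w$ has the value $\epsilon=(-1)^d$ on each reflection. Remove small open balls around these points from the tube $\rr\times D^{d-1}$ and divide by $D$. We get a compact manifold $C$ whose boundary consists of two copies of $\rr P^{d-1}$ and of
$$Q=(\rr\times S^{d-2})/D=\rr P^{d-1}\#\rr P^{d-1}.$$

By \eqref{unil} there is a non-zero element $x$ in the summand $\UNil_d(\zz;\zz^\epsilon,\zz^\epsilon)$ of $L_d(\zz D,w)$. This summand is complementary to the image of $H_d^D(\eub D;\bfL^w)$ \cite{Ca,CDK14}. Decorations play no role here, because $\Wh_q(D)=0$ for $q\le1$.

As $\dim Q\ge5$, Wall realization \cite{W70} gives a PL normal map of degree one
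$$g\colon(K;Q,Q')\to(Q\times[0,1];Q\times\{0\},Q\times\{1\})$$
with $K$ connected and with surgery obstruction $x$. It is the identity on $Q$ and a homotopy equivalence $h$ on $Q'$.

Apply Theorem \ref{hyp} to $K$ and put $\Gamma=\pi_1R$. This group is hyperbolic relative to two infinite dihedral subgroups, hence hyperbolic \cite{Os}. The maps $R\to K\to Q$ induce a homomorphism $r\colon\Gamma\to D$. It respects the orientation characters and is bijective on the fundamental group of either boundary component.

A non-trivial finite subgroup $H\subset\Gamma$ fixes a point of $\widehat R$, which must be a cone point. Its fixed set is convex, so this point is unique. Therefore the normalizer of $H$, and every finite subgroup containing $H$, lie in the infinite dihedral stabilizer of that point. It follows that $H$ has order two and is self-normalizing. Thus $\Gamma$ satisfies (F) and (M).

\emph{The aspherical manifold.} Let $\pi$ be the preimage under $r$ of the translation subgroup of $D$. The corresponding double covering of $R$ is orientable. Its two boundary components are homotopy equivalent to $S^1\times S^{d-2}$, hence homeomorphic to it. Attach $S^1\times D^{d-1}$ to each, and call the resulting closed manifold $M$. Then $\pi_1M=\pi$, and $\wt M$ arises from $\wt R$ by attaching a contractible space to each boundary component. So $\wt M\simeq\widehat R$ is contractible.

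\emph{The obstruction.} Form
$$X=C\cup_QR\cup_h(Q\times[0,1])\cup_{Q\times\{0\}}C.$$
Together with the four projective spaces in the two copies of $C$, this is a finite Poincar\'e pair with fundamental group $\Gamma$. Each element of order two preserves exactly one boundary sphere of $\wt X$. Coning off these spheres gives a space homotopy equivalent to $\widehat R$. Hence $X$ is the Poincar\'e complement of $\Gamma$.

The identities of $C$ and $R$, together with $g$, define a normal map of degree one
$$f\colon C\cup_QR\cup_{Q'}K\cup_QC\longrightarrow X.$$
Its surgery obstruction is $\pm j_*x$, where $j\colon D\to\Gamma$ is induced by the inclusion of $Q\times[0,1]$ and satisfies $r\circ j=\id$. The obstruction of $f\times\id_{S^1}$ projects to that of $f$ under the Shaneson splitting. By Theorem \ref{tso} (b), $\pm o(\Gamma)$ is therefore the image of $j_*x$ in the exact sequence
$$H_d^\Gamma(\eub\Gamma;\bfL^w)\to L_d^{\langle-\infty\rangle}(\zz\Gamma,w)\to U_d(\Gamma).$$

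Suppose $o(\Gamma)=0$. Then $j_*x$ comes from $H_d^\Gamma(\eub\Gamma;\bfL^w)$. This assembly map is natural for homomorphisms respecting the orientation characters. So $x=r_*j_*x$ comes from $H_d^D(\eub D;\bfL^w)$, contrary to the choice of $x$. Hence $o(\Gamma)\ne0$, and $\Gamma$ has no manifold model by Theorem \ref{main}.

Finally, $\pi$ is torsionfree and non-elementary hyperbolic, so its center is trivial. The extension $\Gamma$ is therefore determined by $\zz/2\to\Out(\pi)$. This map is injective, since otherwise $\Gamma\cong\pi\times\zz/2$ would violate (F). If an involution of a closed manifold homotopy equivalent to $M$ induced it, then $\Gamma$ would act on the universal covering as the group of lifts. That covering would be a manifold model.
\qedl

\end{document}
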